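\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\re}{\mathrm{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{On Dedekind's Conjecture in a Half-Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
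\maketitle

\begin{abstract}
For every extension $E/F$ of number fields of degree $n$, the quotient $\zeta_E(s)/\zeta_F(s)$ is shown to be holomorphic for $\re(s)>1-(n!)^{-3}$, with no hypothesis on the Galois group or on the zeros of $\zeta_F(s)$. The mirabolic trace formula for $\mathfrak{gl}(n)$ shows that a pole anywhere in the critical strip must be shared by many $S_n$-extensions of $F$. Near the edge of the strip this contradicts a density estimate.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $E/F$ be an extension of number fields of degree $n$. Dedekind's conjecture asserts that
\begin{equation}\label{quotient}
\zeta_E(s)/\zeta_F(s)
\end{equation}
is entire. Aramata \cite{Ar33} and Brauer \cite{Br47} proved it for Galois extensions, and Uchida \cite{U75} and van der Waall \cite{vdW75} for extensions with solvable Galois closure. Some further cases follow from modularity theorems, see for instance \cite{Ca13}.

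For a general extension, (\ref{quotient}) is holomorphic in the classical zero-free region of $\zeta_F(s)$, which narrows as the height or the discriminant grows. The method of Heilbronn \cite{H73} and Stark \cite{S74} applies at simple zeros of the zeta function of the Galois closure. Lemke Oliver, Thorner and Zaman \cite{LTZ24}, building on \cite{TZ23}, obtained much wider regions for most members of a family of fields. Their theorem allows exceptions, so it says nothing about a given field.

The conjecture entered the theory of the trace formula when Zagier \cite{Z81} and Jacquet--Zagier \cite{JZ87} integrated the automorphic kernel against an Eisenstein series. Their identity has Dedekind zeta functions on one side and Rankin--Selberg $L$-functions on the other. It links (\ref{quotient}) to the holomorphy of adjoint $L$-functions, as Flicker \cite{F92} and Yang \cite{Y20} showed in higher rank. Cheng \cite{Ch20} introduced its analogue for $\mathfrak{gl}(n)$, a deformation of the trace formula of Chaudouard \cite{C02}. For suitable test functions this \emph{mirabolic trace formula} reads
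\begin{equation}\label{intro tf}
\sum_p I_p(s;f)=\sum_p I_p(s;\widehat f),
\end{equation}
where $p$ runs over monic irreducible polynomials of degree $n$, and $I_p$ is a multiple of the zeta function of $F[x]/(p)$. Thus (\ref{intro tf}) is a linear relation among the zeta functions of different fields at one and the same point $s$.

This paper uses that relation to pass from most fields to every field. The main result is that, for every $E/F$ of degree $n$,
\begin{equation}
\zeta_E(s)/\zeta_F(s)\quad\text{is holomorphic for}\quad\re(s)>1-(n!)^{-3}.
\tag{Theorem \ref{main}}
\end{equation}
The width of the region depends neither on the two fields nor on the height, and the theorem allows a twist by any unitary Hecke character of $F$. The main step is valid in the whole critical strip. If (\ref{quotient}) has a pole at $s_0$, then
\begin{equation}
\sum_{E'}d_{E'}^{-\kappa}=\infty\quad\text{for all}\quad\kappa<\frac1{2n-2},
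\tag{Theorem \ref{propagation}}
\end{equation}
where $E'$ runs over the $S_n$-extensions of $F$ for which $\zeta_{E'}/\zeta_F$ also has a pole at $s_0$, and $d_{E'}$ is the absolute discriminant. When $s_0$ is close to the line $\re(s)=1$, the method of \cite{LTZ24} shows that there are fewer such fields than this.

Passing from one orbit to another by a simple trace formula on the Lie algebra is a device of Waldspurger \cite{W97}. Theorem \ref{propagation} may be compared with the theorem of Vign\'eras \cite{V77} on modular forms of half-integral weight supported on finitely many square classes, and with the propagation of poles of two-dimensional Artin $L$-functions found by Booker \cite{Bo03}. The general formula in \cite{Ch20} has a convergence problem, noted there. Only the elliptic case is needed here, and it is proved below.

The full conjecture is not proved, and poles on the critical line are not excluded. The conclusion of Theorem \ref{main} is immediate for a base field whose zeta function is known not to vanish in the half-plane. This would apply to abelian $F$, given the Riemann hypothesis for Dirichlet $L$-functions, which is the subject of the recent preprint \cite{L26}. Here $F$ is arbitrary and no zero-free half-plane is used.

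\section{Preliminaries and the example of $\mathfrak{gl}(2)$}

\paragraph{Algebraic conventions}
Fix $n\geq2$ and put $\nu=n(n-1)/2$. Write $G=\mathrm{GL}(n)$, with center $Z$ and Lie algebra $\g$, and write $V$ for the space of row vectors. Let $\cP$ be the affine space of monic polynomials of degree $n$, let $c:\g\to\cP$ be the characteristic polynomial, and let $\Delta$ be the discriminant. The regular semisimple locus $\g^{\mathrm{rs}}$ is defined by $\Delta(c(X))\neq0$.

The group $G$ acts on $\g\times V$ by $(X,v^*)g=(g^{-1}Xg,v^*g)$. Let $D(X,v^*)$ be the determinant of the matrix with rows $v^*,v^*X,\dots,v^*X^{n-1}$. The action of $g$ multiplies $D$ by $\det g$. For $p\in\cP$, let $X_p$ be the matrix of multiplication by $x$ modulo $p$ in the basis $1,x,\dots,x^{n-1}$, and let $e^*=(1,0,\dots,0)$. Then
\begin{equation}\label{chart}
\cP\times G\longrightarrow\{D\text{ invertible}\},\qquad(p,g)\longmapsto(X_p,e^*)g
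\end{equation}
is an isomorphism of schemes over $\mathbb Z$. Its inverse is given by $c(X)$ and the matrix whose determinant is $D$.

For irreducible $p\in\cP(F)$ put $E_p=F[x]/(p)$. An \emph{$S_n$-extension} is an extension of degree $n$ whose Galois closure has group $S_n$. Extensions are counted up to $F$-isomorphism.

\paragraph{Analytic conventions}
Fix a number field $F$ with adele ring $\A=F_\infty\times\A_{\mathrm{fin}}$, and a unitary character $\chi$ of $\A^\times/F^\times$. Put
\[
\omega_s=\chi|\cdot|^s,\qquad L_E(s)=L(s,\chi\circ\N_{E/F}).
\]
$L$-functions are taken without archimedean factors. A superscript $S$ removes the Euler factors above a finite set $S$ of places, which does not change orders of vanishing in $\re(s)>0$.

Fix a non-trivial character $\psi$ of $\A/F$, and put $\widehat f(Y)=\int f(X)\psi(-\tr XY)\,dX$ with the self-dual measure, both locally and globally. At a finite place $v$, let $O_v$ be the ring of integers, $\varpi_v$ a uniformizer and $q_v$ the size of the residue field, and give $G(O_v)$ volume one. Call $v$ \emph{good} if $q_v$ is odd, $\chi_v$ is unramified and $\psi_v$ has conductor $O_v$. The \emph{standard} test functions at a good place are the characteristic functions of $\g(O_v)$ and $V(O_v)$. The first is its own Fourier transform.

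\paragraph{Mirabolic orbital integrals}
For Schwartz functions $f$ on $\g(F_v)$ and $\Phi$ on $V(F_v)$, define
\[
I_v(p,s;f,\Phi)=\int_{G(F_v)}f(g^{-1}X_pg)\,\Phi(e^*g)\,\omega_s(\det g)\,dg.
\]
The Jacobian of (\ref{chart}) is a unit over $\mathbb Z$, hence a power of $\det g$ up to sign. Equivariance determines the power, and gives
\begin{equation}\label{jacobian}
dX\,dv^*=\gamma_v|\det g|\,dp\,dg
\end{equation}
for a constant $\gamma_v>0$. At a good place, $\gamma_v=\prod_{j=1}^n(1-q_v^{-j})\geq1/4$. For separable $p$ it follows that
\begin{equation}\label{fiber}
I_v(p,s;f,\Phi)=\gamma_v^{-1}\int_{c(X)=p}f(X)W_s(X)\,\frac{dX}{dp},
\end{equation}
where $W_s(X)=\int\Phi(v^*)\,\omega_{s-1}(D(X,v^*))\,dv^*$.

On $\g^{\mathrm{rs}}$ the map $c$ is a submersion. There $D(X,\cdot)$ is, in suitable linear coordinates, a nonzero multiple of the norm form of the \'etale algebra $F_v[X]$. Locally, the coordinates and the multiple can be chosen continuous in $X$. So $W_s(X)$ is a Tate integral, which converges absolutely for $\re(s)>0$, locally uniformly in $s$ and $X$. This gives the first two of the following facts. All three also hold with $F_\infty$ in place of $F_v$.
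\begin{itemize}
\item[(I1)] If $f$ has compact support and $p$ is separable, then $I_v$ is holomorphic for $\re(s)>0$.
\item[(I2)] If $f$ has compact support inside $\g^{\mathrm{rs}}(F_v)$, then for fixed $s$ with $\re(s)>0$ the integral $I_v$ is bounded as a function of $p$.
\item[(I3)] Fix $p$ and $s$. If $f,\Phi\geq0$ are positive at $X_p,e^*$ and are supported sufficiently near these points, then $I_v\neq0$. Indeed, by (\ref{chart}) the integrand is supported near $g=1$.
\end{itemize}

\paragraph{Zeta functions of orders}
Let $v$ be good, let $f,\Phi$ be standard, and let $p\in\cP(O_v)$ be separable. The lattices $V(O_v)g^{-1}$ which contribute to $I_v$ are the fractional ideals containing the order $O_v[x]/(p)$. This order is isomorphic to its $O_v$-dual, so
\begin{equation}\label{ideals}
I_v(p,s;f,\Phi)=Z_{v,p}\big(\omega_s(\varpi_v)\big),\qquad Z_{v,p}(T)=\sum_\fa T^{\,\mathrm{length}(O_v[x]/\fa)}.
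\end{equation}
Here $\fa$ runs over the ideals of finite index in $O_v[x]$ which contain $p$, and lengths are taken over $O_v$.

Let $\ell_v$ be the colength of the order in its normalization, and let $n_1,n_2,\dots$ be the residue degrees of the factors of $F_v[x]/(p)$. By a theorem of Yun \cite[Theorem 2.5]{Yu13},
\[
P_{v,p}(T)=Z_{v,p}(T)\prod_j(1-T^{n_j})
\]
is a polynomial of degree $2\ell_v$ with constant term one, and
\begin{equation}\label{yun}
P_{v,p}(T)=(q_vT^2)^{\ell_v}P_{v,p}(q_v^{-1}T^{-1}).
\end{equation}

\paragraph{The elliptic trace formula}
All global test functions will be products of a Schwartz function over $F_\infty$ and of local functions at the finite places. The mirabolic Eisenstein series is
\[
\mathrm{Eis}(g,s;\Phi)=\omega_s(\det g)\int_{\A^\times/F^\times}\ \sum_{0\neq v^*\in V(F)}\Phi(zv^*g)\,\omega_s(z)^n\,d^\times z.
\]
It converges for $\re(s)>1$ and continues meromorphically, with at most two poles, on the lines $\re(s)=0,1$. It has moderate growth in $g$, locally uniformly in $s$ away from the poles \cite[\S4]{JS81}. For $p\in\cP(F)$ put
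\[
K_p(g;f)=\sum_{X\in\g(F),\ c(X)=p}f(g^{-1}Xg),
\]
and for irreducible $p$ put
\[
I_p(s;f)=\int_{Z(\A)G(F)\backslash G(\A)}K_p(g;f)\,\mathrm{Eis}(g,s;\Phi)\,dg.
\]
Call $f$ \emph{elliptic} if $K_p(\cdot\,;f)=0$ for all reducible $p$. Sums of the $I_p$ always run over irreducible $p$.

\begin{proposition}\label{tf}
The following statements hold in the strip $0<\re(s)<1$.
\begin{itemize}
\item[(i)] The series $\sum_pI_p(s;f)$ converges absolutely and locally uniformly. Each Taylor coefficient of $I_p(s;f)$ is a tempered distribution in $f_\infty$.
\item[(ii)] Suppose that $f,\Phi$ are standard outside $S$ and that $f_\infty$ has compact support. Then $I_p=0$ unless $p$ is integral outside $S$, in which case
\begin{equation}\label{euler}
I_p(s;f)=L^S_{E_p}(s)\cdot\prod_{v\notin S}P_{v,p}\big(\omega_s(\varpi_v)\big)\cdot I_S(p,s;f,\Phi),
\end{equation}
where $I_S$ is the product of the local integrals over $S$. For arbitrary $f_\infty$, the order of $I_p(s;f)$ at any point is at least that of $L_{E_p}(s)$.
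\item[(iii)] If $f$ and $\widehat f$ are both elliptic, then $\sum_pI_p(s;f)=\sum_pI_p(s;\widehat f)$.
\end{itemize}
\end{proposition}

\begin{proof}
By reduction theory one may take $g=ak$, where $k$ lies in a fixed compact set and $a$ is diagonal with real entries $a_1\geq\dots\geq a_n>0$, embedded in $F_\infty$. Put $H=a_1/a_n$. The matrices $X\in\g(F)$ with $f(g^{-1}Xg)\neq0$ have entries in a fractional ideal which depends only on $f_{\mathrm{fin}}$. If $c(X)$ is irreducible, then for each $m<n$ some entry $X_{ij}$ with $j\leq m<i$ is nonzero. The entries of $a^{-1}Xa$ are $X_{ij}a_j/a_i$, so
\[
\|a^{-1}Xa\|\gg\max_m\frac{a_m}{a_{m+1}}\geq H^{1/(n-1)},\qquad\|a^{-1}Xa\|\gg H^{-1}\|X\|.
\]
Hence, for every $A$, the sum of $|f(g^{-1}Xg)|$ over these $X$ is at most $H^{-A}$ times a Schwartz seminorm of $f_\infty$. The Eisenstein series is bounded by a power of $H$, and the quotient has finite volume. This proves (i), and shows that $I_p$ is meromorphic on $\mathbb C$. Poisson summation gives $\sum_pK_p(g;f)=\sum_pK_p(g;\widehat f)$, summed over all of $\cP(F)$, and (iii) follows.

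If $c(X)$ is irreducible, then $D(X,v^*)\neq0$ for every nonzero $v^*\in V(F)$. By (\ref{chart}), the group $G(F)$ acts simply transitively on the pairs $(X,v^*)$ with $c(X)=p$ and $v^*\neq0$. Unfolding gives, for all $f$,
\begin{equation}\label{unfold}
I_p(s;f)=\int_{G(\A)}f(g^{-1}X_pg)\,\Phi(e^*g)\,\omega_s(\det g)\,dg\qquad(\re(s)>1).
\end{equation}
Now (\ref{euler}) follows from (\ref{ideals}), (I1) and analytic continuation. The inequality of orders follows for compactly supported $f_\infty$, and then for all $f_\infty$ by (i) and density.
\end{proof}

\paragraph{The example of $\mathfrak{gl}(2)$}
The following special case of Lemma \ref{split} shows what the Eisenstein series contributes. Let $n=2$ and $\chi=1$. Let $v$ be a good place at which $p$ has distinct roots in the residue field. Let $\widehat f$ be the characteristic function of the integral matrices whose characteristic polynomial is irreducible modulo $\varpi_v$, and let $\Phi$ be standard. Formula (\ref{iwasawa}) below gives
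\[
I_v(p,s;f,\Phi)=\frac{1-q_v^{-1}}2\cdot\frac{1-q_v^{s-1}}{1-q_v^{-s}}.
\]
This vanishes at $s=1$, where it is a multiple of an ordinary orbital integral. It does not vanish for $0<\re(s)<1$. Inside the strip, the trace formula can therefore relate a field which is split at $v$ to fields which are all inert at $v$. In higher rank, this is how an arbitrary Galois group is replaced by $S_n$.

\section{Propagation of the minimal order}

\paragraph{Fields of minimal order}
Fix $s_0$ with $\sigma=\re(s_0)\in[1/2,1)$, and put
\[
k=\min_{[E:F]=n}\ord_{s_0}L_E(s).
\]
Let $\cM$ be the set of $S_n$-extensions $E/F$ with $\ord_{s_0}L_E=k$. Write $J_p(f)$ for the coefficient of $(s-s_0)^k$ in $I_p(s;f)$. By Proposition \ref{tf}(ii), $J_p(f)\neq0$ implies $\ord_{s_0}L_{E_p}=k$. Where (\ref{euler}) applies, $J_p(f)$ is the $k$th Taylor coefficient of $L^S_{E_p}$ times the values of the other factors at $s_0$. The local lemmas used in this section are proved in the appendix.

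\begin{proposition}\label{nonempty}
The set $\cM$ is not empty.
\end{proposition}

\begin{proof}
Choose an irreducible $p_0\in\cP(O_F)$ with $\ord_{s_0}L_{E_{p_0}}=k$. Let $S_0$ consist of the archimedean places, the finite places which are not good, and the divisors of $\Delta(p_0)$.

Choose three places $v_1,v_2,v_3\notin S_0$ of large norm at which $p_0$ splits completely. At these places take the test functions of Lemma \ref{split} for the partitions
\[
[n],\qquad[n-1,1],\qquad[2,1,\dots,1].
\]
If $K_p(\cdot\,;\widehat f)\neq0$, then the Galois group of $p$ contains an $n$-cycle, an $(n-1)$-cycle and a transposition, so it is $S_n$. In particular $\widehat f$ is elliptic.

At the places of $S_0$ take test functions as in (I3), and elsewhere take the standard ones. The rational points of $c(\mathrm{supp}\,f_{\mathrm{fin}})$ are discrete in $\cP(F_\infty)$. After shrinking the support of $f_\infty$, one therefore has $K_p(\cdot\,;f)=0$ for $p\neq p_0$. By (\ref{euler}) and Proposition \ref{tf}(iii),
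\[
0\neq J_{p_0}(f)=\sum_pJ_p(\widehat f).
\]
Any nonzero term on the right has $E_p\in\cM$.
\end{proof}

\begin{theorem}[Propagation]\label{propagation}
The series $\sum_{E\in\cM}d_E^{-\kappa}$ diverges for every $\kappa<1/(2n-2)$.
\end{theorem}

\begin{proof}
\emph{The test functions.} Choose $p_1\in\cP(O_F)$ with $E_{p_1}\in\cM$. Define $S_0$, the places $v_1,v_2,v_3$ and the test functions at these three places as in the last proof, with $p_1$ in place of $p_0$. Since $p_1$ has Galois group $S_n$, there is a further place $u\notin S_0$ modulo which $p_1$ is irreducible. Put $S=S_0\cup\{v_1,v_2,v_3,u\}$.

Use Lemma \ref{regular}(i) at the finite places of $S_0$, and the standard functions at $u$ and outside $S$. Then $f_\infty\mapsto J_{p_1}(f)$ is a tempered distribution. On compactly supported functions it is a nonzero multiple of $I_\infty(p_1,s_0;f_\infty,\Phi_\infty)$. By Lemma \ref{regular}(ii), one can choose $\Phi_\infty$ and $f_\infty$ so that
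\[
J_{p_1}(f)\neq0,\qquad\widehat f_\infty\in C_c^\infty(\g^{\mathrm{rs}}(F_\infty)).
\]
For $i\geq1$, let $f^{(i)}$ be obtained from $f$ by replacing $f_u$ with the function $\varphi_i$ of Lemma \ref{inert}. Put $t=q_u^{2i}$. The function $f^{(i)}$ is elliptic because of the place $u$, and its Fourier transform is elliptic because of $v_1$. Hence
\begin{equation}\label{identity}
\sum_pJ_p(f^{(i)})=\sum_pJ_p(\widehat{f^{(i)}}).
\end{equation}
Implied constants in the rest of the proof are independent of $i$, $p$ and $E$.

\emph{The left side.} By Lemma \ref{inert}(i), (\ref{unfold}) and analytic continuation, $J_p(f^{(i)})=a_i(p)J_p(f)$. Here $|a_i(p)|\leq1$ and $a_i(p_1)=1$, and for each $p\neq p_1$ one has $a_i(p)=0$ when $i$ is large. Also $\sum_p|J_p(f)|<\infty$ by Proposition \ref{tf}(i) and Cauchy's formula. By dominated convergence, the left side of (\ref{identity}) tends to $J_{p_1}(f)\neq0$.

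\emph{One term on the right side.} Suppose that $p$ contributes to the right side, and put $E=E_p$. Then $E\in\cM$, and $p$ is integral outside $S$. At each place of $S$ other than $u$, it lies in a fixed compact set of separable polynomials. By Lemma \ref{inert}(ii), $|\Delta(p)|_u=t^{2\nu}$.

Put $\iota=\prod_{v\notin S}q_v^{\ell_v}$. The contribution of the places of $S$ to $d_E$ is bounded, so the product formula gives
\begin{equation}\label{index}
d_E\,\iota^2\asymp t^{2\nu}.
\end{equation}
Put $\theta=\min(1-\sigma,1/n)>0$. The factors of (\ref{euler}) are bounded as follows.
\begin{itemize}
\item The $k$th Taylor coefficient of $L_E^S$ is $\ll d_E^{(1-\sigma)/2+\varepsilon}$, by the convexity bound \cite[Chapter 5]{IK04} and Cauchy's formula.
\item The product of the $P_{v,p}$ is $\ll\iota^{1-\sigma-\theta+\varepsilon}$, by Corollary \ref{polynomial} and the divisor bound.
\item The integrals at the places of $S$ other than $u$ are $\ll1$, by (I2).
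\item The integral at $u$ is $\ll t^{-n-\nu(1-\sigma)}$, by Lemma \ref{inert}(ii).
\end{itemize}
Multiplying these, using (\ref{index}) and renaming $\varepsilon$, one obtains
\begin{equation}\label{one term}
J_p(\widehat{f^{(i)}})\ll t^{-n+\varepsilon}\,\iota^{-\theta}\ll t^{-n+\varepsilon}\,(d_Et^{-2\nu})^{\theta/2}.
\end{equation}

\emph{The terms belonging to one field.} Let $\alpha\in E$ be a root of a contributing polynomial. Its complex conjugates over $\mathbb Q$ are bounded. Moreover $\mathfrak c\,\fp_u^{2i}\alpha\subset O_E$ for a fixed nonzero ideal $\mathfrak c$ of $O_F$, where $\fp_u$ is the prime ideal of $u$. By Minkowski's theorem, $\mathfrak c\,\fp_u^{2i}$ contains a nonzero $\tau$ whose conjugates are all $\ll t^{1/[F:\mathbb Q]}$. The integer $\tau\alpha$ generates $E$ over $F$ and determines $p$. By Lemma \ref{count} below, the number of contributing polynomials with $E_p\simeq E$ is
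\begin{equation}\label{multiplicity}
\ll t^n\,d_E^{-1/(2n-2)}.
\end{equation}

\emph{Conclusion.} Put $\eta=\min\big(\frac\theta2,\frac1{2n-2}-\kappa\big)>0$. Since $d_Et^{-2\nu}\ll1$, the exponent $\theta/2$ in (\ref{one term}) may be replaced by $\eta$. With (\ref{multiplicity}), this bounds the right side of (\ref{identity}) by a constant times
\[
t^{\varepsilon-2\nu\eta}\sum_{E\in\cM}d_E^{-\kappa}.
\]
If the series converged, this would tend to zero for small $\varepsilon$. But the left side has a nonzero limit.
\end{proof}

\begin{lemma}\label{count}
Let $[E:F]=n$ and $h\geq1$. The number of $\alpha\in O_E$ which generate $E$ over $F$, and whose conjugates all have absolute value at most $h$, is $\ll_{F,n}h^{[E:\mathbb Q]}d_E^{-1/(2n-2)}$.
\end{lemma}

\begin{proof}
Assume that there is such an $\alpha$. Let $\lambda_j$ be the successive minima of $O_E\subset E\otimes\mathbb R$ for the maximum norm. They satisfy $\lambda_j\geq1$ and $\prod_j\lambda_j\asymp d_E^{1/2}$. The products of $1,\alpha,\dots,\alpha^{n-1}$ with a fixed basis of $O_F$ are linearly independent, so $\lambda_j\ll h^{n-1}$. Hence $\min(h,\lambda_j)\gg\lambda_j^{1/(n-1)}$. The number of lattice points of norm at most $h$ is
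\[
\ll\prod_j\max(1,h/\lambda_j)=\prod_j\frac h{\min(h,\lambda_j)}\ll h^{[E:\mathbb Q]}d_E^{-1/(2n-2)}.\qedhere
\]
\end{proof}

\section{Cancellation of poles}

\paragraph{Exceptional extensions}
Put $\delta_n=(n!)^{-3}$. Given $s_0$ with $0<\re(s_0)<1$, call an $S_n$-extension $E/F$ \emph{exceptional} if $\ord_{s_0}L_E\neq\ord_{s_0}L_F$. The next two statements follow the method of \cite{TZ23,LTZ24}. Proofs are included because the twist by $\chi$ is needed, along with an exponent independent of $F$.

Call a representation of $S_n$ \emph{admissible} if it is induced from a linear character $\xi$ of a subgroup $H$ such that $\xi$ is non-trivial on $H\cap A_n$. By Frobenius reciprocity, it contains neither the trivial character nor the sign character. For $n\geq5$, all its irreducible constituents are therefore faithful. For a representation $\pi$ of $S_n$, let $\pi_E$ be the corresponding Artin representation of the Galois closure of $E/F$.

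\begin{lemma}\label{heilbronn}
If $n\geq5$ and $E$ is exceptional, then $L(s_0,\pi_E\otimes\chi)=0$ for some admissible $\pi$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the Heilbronn character, the class function on $S_n$ defined by $\langle\Theta,\pi\rangle=\ord_{s_0}L(s,\pi_E\otimes\chi)$ for all $\pi$. For admissible $\pi$ this is the order of a Hecke $L$-function, so it is non-negative. Suppose that it is zero for all admissible $\pi$.

Let $H\subset S_n$ be nilpotent, and consider an irreducible representation of $H$ which is non-trivial on $H\cap A_n$. It is induced from a linear character $\xi$ of a subgroup $H'$. If $\xi$ were trivial on $H'\cap A_n$, it would be the restriction of $1$ or $\mathrm{sgn}$, and so would the irreducible representation. Thus its induction to $S_n$ is admissible, and $\Theta|_H$ is orthogonal to it. It follows that $\Theta|_H$ is constant on the cosets of $H\cap A_n$.

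Cyclic subgroups now give $\Theta(g)=\Theta(1)$ for even $g$. For odd $g$ they give $\Theta(g)=\Theta(g^a)$, where $a$ is the odd part of the order of $g$. The odd element $g^a$ is conjugate into a fixed Sylow $2$-subgroup, so $\Theta$ is also constant on the odd elements. Hence $\Theta$ is a combination of $1$ and $\mathrm{sgn}$, and is orthogonal to the standard representation $\rho$ of dimension $n-1$. Since $L_E/L_F=L(s,\rho_E\otimes\chi)$, the field $E$ is not exceptional.
\end{proof}

\begin{proposition}\label{density}
Let $n\geq5$ and $1-\delta_n<\re(s_0)<1$. The number of exceptional extensions with $d_E\leq B$ is $\ll B^{5/n!}$, where the constant depends on $F,n,\chi,s_0$.
\end{proposition}

\begin{proof}
Fix an admissible $\pi$, of dimension $r\leq n!$. A Galois field with group $S_n$ has a bounded number of subfields. By Lemma \ref{heilbronn}, it therefore suffices to bound the size $R\geq1$ of a set of $S_n$-extensions with distinct Galois closures, with $d_E\leq B$ and with $L(s_0,\pi_E\otimes\chi)=0$. Sums over $E$ will run over this set.

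The different of a compositum divides the product of the differents, and $\pi$ is contained in the regular representation. Hence the conductor of $\pi_E$ has norm at most $Q=B^{n!}$.

Let $\lambda_E(\fp)$ be the coefficient of $\N\fp^{-s}$ in the Euler factor of $L(s,\pi_E)$ at $\fp$, so that $|\lambda_E(\fp)|\leq r$. Extend it multiplicatively to squarefree ideals. For a fixed finite set $S$ containing all places which are not good, put
\[
\mathcal L_E(s)=L^S(s,\pi_E\otimes\chi),\qquad H_E(s)=\mathcal L_E(s)\prod_{\fp\notin S}\big(1-\lambda_E(\fp)\chi(\fp)\N\fp^{-s}\big).
\]
The Hecke $L$-function $\mathcal L_E$ is entire, because $\pi$ has no constituent of dimension one. The Euler factors of $H_E$ are $1+O_r(\N\fp^{-2\re(s)})$. One can therefore choose $S$, independently of $E$ and $B$, so that
\begin{equation}\label{near one}
|H_E(s)-1|\leq1/10\qquad(\re(s)\geq3/4).
\end{equation}
Below, $\fm$ runs over squarefree ideals prime to $S$.

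\emph{A large sieve inequality.} Let $E\neq E'$. The constituents of $\pi$ are faithful, so $\pi_E$ and $\pi_{E'}$ have none in common. By Mackey's formula, $\pi_E\otimes\overline{\pi_{E'}}$ is a sum of representations induced from linear characters, and none of these characters is trivial. Its $L$-function is thus a product of entire Hecke $L$-functions. Its conductor has norm at most $Q^{2r}$.

The series $\sum_\fm\lambda_E(\fm)\overline{\lambda_{E'}(\fm)}\N\fm^{-s}$ is this $L$-function times an Euler product which is holomorphic and $\ll Q^\varepsilon$ for $\re(s)\geq3/4$. Mellin inversion and the convexity bound on the line $\re(s)=3/4$ give
\[
\sum_\fm\lambda_E(\fm)\overline{\lambda_{E'}(\fm)}\,e^{-\N\fm/y}\ll y^{3/4}Q^{r/4+\varepsilon}.
\]
For $E=E'$ the sum is $\ll y^{1+\varepsilon}$. Put $y_0=R^4Q^r$. For $y\geq y_0$, the matrix of these sums has operator norm $\ll y^{1+\varepsilon}$. By duality, for all complex numbers $b_\fm$,
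\begin{equation}\label{sieve}
\sum_E\Big|\sum_{\N\fm\leq y}b_\fm\lambda_E(\fm)\Big|^2\ll y^{1+\varepsilon}\sum_{\N\fm\leq y}|b_\fm|^2\qquad(y\geq y_0).
\end{equation}

\emph{Detection of the zero.} Put
\begin{align*}
M_E(s)&=\sum_{\N\fm\leq y_0}\mu(\fm)\lambda_E(\fm)\chi(\fm)\N\fm^{-s},\\
\Psi(s)&=e^{(s-s_0)^2}\sum_E\big(H_E(s)-\mathcal L_E(s)M_E(s)\big)^2.
\end{align*}
Since $\mathcal L_E(s_0)=0$, the bound (\ref{near one}) gives $|\Psi(s_0)|\geq R/2$. Put $b=\re(s_0)+\delta_n>1$. The function $\Psi$ is holomorphic and bounded on the strip $3/4\leq\re(s)\leq b$.

On the right edge, $\mathcal L_E\ll1$, and $H_E-\mathcal L_EM_E$ is $\mathcal L_E$ times the tail $\N\fm>y_0$ of the series defining $M_E$. By (\ref{sieve}), the part $y<\N\fm\leq2y$ of this tail has $\ell^2$-norm over $E$ at most $O(y^{1-b+\varepsilon})$. Summing over dyadic $y$ gives $\Psi\ll1$.

On the left edge, $M_E\ll y_0^{1/4+\varepsilon}$, and $\mathcal L_E$ is bounded by $Q^{1/8+\varepsilon}$ times a power of $2+|s|$. Hence $\Psi\ll RQ^{1/4}y_0^{1/2+\varepsilon}\ll y_0$.

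The three lines theorem now gives
\[
R\ll y_0^{\delta_n/(b-3/4)}\leq(R^4Q^r)^{4\delta_n}.
\]
As $16\delta_n\leq1/5$, it follows that $R\ll Q^{5r\delta_n}\leq B^{5/n!}$.
\end{proof}

\begin{theorem}[Dedekind's conjecture in a half-plane]\label{main}
Let $E/F$ be an extension of number fields of degree $n\geq2$, and let $\chi$ be a unitary Hecke character of $F$. Then
\[
L(s,\chi\circ\N_{E/F})/L(s,\chi)
\]
is holomorphic for $1-(n!)^{-3}<\re(s)<1$. The quotient $\zeta_E(s)/\zeta_F(s)$ is holomorphic in the two half-planes $\re(s)>1-(n!)^{-3}$ and $\re(s)<(n!)^{-3}$.
\end{theorem}

\begin{proof}
Every irreducible representation of a subgroup of $S_4$ is monomial. So for $n\leq4$ the quotient is a product of Hecke $L$-functions, and has no pole in the open critical strip.

Let $n\geq5$, and suppose that there is a pole $s_0$ with $1-\delta_n<\re(s_0)<1$. The minimal order $k$ is then smaller than $\ord_{s_0}L_F$, so every member of $\cM$ is exceptional. By Proposition \ref{density}, the series $\sum_{E'\in\cM}d_{E'}^{-\kappa}$ converges for $\kappa>5/n!$. Since $5/n!<1/(2n-2)$, this contradicts Theorem \ref{propagation}.

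Now let $\chi=1$. For $\re(s)\geq1$, the function $\zeta_F$ has no zeros and the poles at $s=1$ cancel. The strip $0<\re(s)<\delta_n$ is covered by the functional equation. For $\re(s)\leq0$, the trivial zeros of $\zeta_E$ have orders at least those of $\zeta_F$.
\end{proof}

\begin{corollary}
Let $E/F$ be any extension of number fields, and write $\zeta_E(s)/\zeta_F(s)=\sum_{m\geq1}\lambda(m)m^{-s}$. There is $\eta>0$ such that $\sum_{m\leq y}\lambda(m)\ll y^{1-\eta}$.
\end{corollary}

\begin{proof}
Let $\tau$ be real with $|\tau|\geq3$. For $|s-1-i\tau|\leq1/2$ one has the standard formula
\[
\log|\zeta_F(s)|=\sum_z\log|s-z|+O(\log|\tau|),
\]
where $z$ runs over the $O(\log|\tau|)$ zeros within distance one of $1+i\tau$. The mean of $\sum_z\log\big|r-|z-1-i\tau|\big|$ over $r\in[\delta_n/4,\delta_n/2]$ is $O(\log|\tau|)$. Hence $1/\zeta_F\ll|\tau|^{O(1)}$ on some circle about $1+i\tau$ with radius in this interval.

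By Theorem \ref{main} and the maximum principle, $\zeta_E/\zeta_F\ll(1+|s|)^C$ for $\re(s)\geq1-\delta_n/4$, with some integer $C$. Since $\lambda(m)\ll m^\varepsilon$, smoothing the sum over an interval of length $y^{1-2\eta}$ changes it by $O(y^{1-\eta})$. By Mellin inversion, the smoothed sum is $\ll y^{1-\delta_n/4+2\eta(C+2)}$. Take $\eta$ small.
\end{proof}

\begin{remark}
Only Proposition \ref{density} requires $s_0$ to be near the edge of the critical strip. At any point $s_0$, including those on the critical line, Theorem \ref{propagation} gives the following criterion. If $\zeta_E/\zeta_F$ is holomorphic at $s_0$ for all but $O(B^{1/(2n)})$ of the $S_n$-extensions with $d_E\leq B$, then it is holomorphic at $s_0$ for every extension of $F$ of degree $n$.
\end{remark}

\appendix
\section{Appendix: Local integrals}

At a finite place, the index $v$ is dropped from $O_v$, $\varpi_v$ and $q_v$, and $\mathbb F$ denotes the residue field.

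\paragraph{A uniform bound for zeta functions of orders}
The saving $\iota^{-\theta}$ in (\ref{one term}) comes from the fact that the next bound holds to the left of $\sigma=1$.

\begin{lemma}\label{uniform}
For $\sigma>1-1/n$ one has $Z_{v,p}(q^{-\sigma})\ll_{n,\sigma}1$, uniformly in the good place $v$ and in the separable polynomial $p\in\cP(O)$.
\end{lemma}

\begin{proof}
One may assume $\sigma\leq1$. Choose $\vartheta$ with $1-\sigma<\vartheta<1/n$, and put $\eta=\sigma-1+\vartheta>0$ and $\beta=n\vartheta<1$.

Let $\fa\ni p$ be an ideal of finite index $\N\fa$ in $O[x]$. Polynomials of degree less than $n$ surject onto $O[x]/\fa$, so the set of $p'\in\cP(O)$ which lie in $\fa$ has measure $\N\fa^{-1}$. Each such $p'$ satisfies $\N\fa\leq|\mathrm{Res}(p,p')|^{-1}$. Therefore
\[
\N\fa^{-\sigma}\leq\int_{\fa\cap\cP(O)}|\mathrm{Res}(p,p')|^{-\vartheta}\,\N\fa^{-\eta}\,dp'.
\]
Moreover $|\mathrm{Res}(p,p')|^{-\vartheta}\leq\sum_\alpha|p'(\alpha)|^{-\beta}$, where $\alpha$ runs over the $n$ roots of $p$ in an algebraic closure. Sum over $\fa$, and apply (\ref{ideals}) to $p'$ with the trivial character. By (\ref{jacobian}), this gives $Z_{v,p}(q^{-\sigma})\leq4\sum_\alpha A_n(\alpha)$, where
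\[
A_n(\alpha)=\int_{\g(O)\times V(O)}|\det(\alpha-X)|^{-\beta}\,|D(X,v^*)|^{\eta-1}\,dX\,dv^*.
\]

Write $v^*$ as $\varpi^j$ times a primitive vector, and move that vector to $e^*$ by $G(O)$. The sum over $j\geq0$ contributes a factor at most $(1-q^{-n\eta})^{-1}$. Now write
\[
X=\begin{bmatrix}a&w^*\\ *&X'\end{bmatrix},\qquad X'\in\mathfrak{gl}_{n-1}(O).
\]
Row operations give $D(X,e^*)=D(X',w^*)$. For almost all $X'$ one has $\det(\alpha-X)=(b-a)\det(\alpha-X')$, with $b$ independent of $a$. If $a_0\in O$ is nearest to $b$, then $|a-b|\geq|a-a_0|$ for all $a\in O$. Hence
\[
\int_O|a-b|^{-\beta}\,da\leq\int_O|a|^{-\beta}\,da\leq(1-q^{\beta-1})^{-1}.
\]
Thus $A_n(\alpha)\leq(1-2^{-n\eta})^{-1}(1-2^{\beta-1})^{-1}A_{n-1}(\alpha)$, with $\beta$ and $\eta$ unchanged. Iterating down to $A_0=1$ proves the lemma.
\end{proof}

\begin{corollary}\label{polynomial}
Let $1/2\leq\sigma<1$, $\theta=\min(1-\sigma,1/n)$ and $|T|=q^{-\sigma}$. Then $P_{v,p}(T)=1$ if $\ell_v=0$, and in general
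\[
P_{v,p}(T)\ll_{n,\varepsilon}(2\ell_v+1)\,q^{\ell_v(1-\sigma-\theta+\varepsilon)}.
\]
\end{corollary}

\begin{proof}
Write $P_{v,p}=\sum_jc_jT^j$ and put $\sigma_1=1-1/n+\varepsilon$. By Lemma \ref{uniform}, the polynomial is uniformly bounded on the circle of radius $q^{-\sigma_1}$, so $c_j\ll q^{j\sigma_1}$. For $j\leq\ell_v$, equation (\ref{yun}) and $\sigma\geq1/2$ give
\[
|c_{2\ell_v-j}T^{2\ell_v-j}|\leq|c_jT^j|\ll q^{\ell_v\max(0,\sigma_1-\sigma)}.
\]
Finally $\max(0,\sigma_1-\sigma)\leq1-\sigma-\theta+\varepsilon$.
\end{proof}

\paragraph{Test functions at a split place}
For a partition $\lambda\vdash n$, let $\Omega_\lambda\subset\g(O)$ be the set of matrices whose characteristic polynomial modulo $\varpi$ is separable, with irreducible factors of degrees given by $\lambda$.

\begin{lemma}\label{split}
Let $0<\sigma=\re(s)<1$. Let $v$ be good, and let $p\in\cP(O)$ have $n$ distinct roots in $\mathbb F$. Let $\widehat f$ be the characteristic function of $\Omega_\lambda$, and let $\Phi$ be standard. If $q$ is large in terms of $n$ and $\sigma$, then $I_v(p,s;f,\Phi)\neq0$.
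\end{lemma}

\begin{proof}
The function $f$ is supported on $\varpi^{-1}\g(O)$. It is invariant under translation by $\g(O)$ and under conjugation by $G(O)$. So it defines an invariant function $\bar f(Y)=f(\varpi^{-1}Y)$ on $\g(\mathbb F)$, and $\sum_Y|\bar f(Y)|^2\leq1$ by Plancherel's formula. For large $q$ there are $\gg q^n$ separable polynomials of type $\lambda$ over $\mathbb F$, each belonging to $\gg q^{n^2-n}$ matrices. Hence
\[
f(0)=\mathrm{vol}(\Omega_\lambda)\gg1.
\]

The pair $(X_p,e^*)$ is $G(O)$-conjugate to $(X_0,(1,\dots,1))$ with $X_0$ diagonal. Let $U$ be the upper triangular unipotent group, with Lie algebra $\mathfrak u$. The Iwasawa decomposition gives
\begin{equation}\label{iwasawa}
I_v=\int_{U(F_v)}f(u^{-1}X_0u)\,w(u)\,du,\qquad w(u)=\int_{xu\in V(O)}\ \prod_{j=1}^n\omega_s(x_j)\,d^\times x_j,
\end{equation}
where $O^\times$ and $U(O)$ have volume one. The differences of the eigenvalues of $X_0$ are units, so $u\mapsto u^{-1}X_0u-X_0$ is an isomorphism of $O$-schemes $U\to\mathfrak u$. Therefore
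\begin{equation}\label{split error}
\big|I_v-f(0)(1-\omega_s(\varpi))^{-n}\big|\leq\sup_{u\notin U(O)}|w(u)|\cdot\sum_{Y\in\mathfrak u(\mathbb F)}|\bar f(Y)|.
\end{equation}

Let $b(Y)$ be the proportion of Borel subalgebras of $\g(\mathbb F)$ whose nilradical contains $Y$. By invariance, the last sum equals $\sum_{Y\in\g(\mathbb F)}|\bar f(Y)|\,b(Y)$. Now $\sum_Yb(Y)^2$ is the mean size of the intersection of two nilradicals. For a Weyl group element of length $l$, there are $q^l$ Borel subalgebras in that relative position to a given one, and each gives an intersection of size $q^{\nu-l}$. There are at least $q^\nu$ Borel subalgebras in all, so $\sum_Yb(Y)^2\leq n!$. By Cauchy--Schwarz, the sum in (\ref{split error}) is at most $\sqrt{n!}$.

It remains to bound $w(u)$ for $u\notin U(O)$. The integral of $|x|^\sigma d^\times x$ over a coset of $O$ is $\ll1$, and it is $\ll q^{\sigma-1}$ unless the coset is $O$. Given $x_1,\dots,x_{j-1}$, the condition $xu\in V(O)$ confines $x_j$ to one coset of $O$. Integrating successively in $x_n,\dots,x_1$ shows that the vectors $x\notin V(O)$ contribute $O(q^{\sigma-1})$.

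Since $u\notin U(O)$, the remaining vectors form a proper sublattice of $V(O)$. So some coordinate is confined, given the others, to one class modulo $\varpi$. These vectors contribute $O(q^{-\sigma})$. Altogether, $I_v=f(0)+O(q^{-\sigma}+q^{\sigma-1})$.
\end{proof}

\paragraph{Fourier transforms with regular support}
The remaining lemmas use the identity
\begin{equation}\label{phase}
\tr\big(X_p(X-X_p)\big)=-\tfrac12\tr\big((X-X_p)^2\big)\qquad\text{if }c(X)=p,
\end{equation}
which follows from $\tr X^2=\tr X_p^2$.

\begin{lemma}\label{regular}
Let $p\in\cP(F)$ be separable, and let $\re(s)>0$.
\begin{itemize}
\item[(i)] At every finite place there are $f,\Phi$ such that $\widehat f$ is supported in $\g^{\mathrm{rs}}(F_v)$ and $I_v(p,s;f,\Phi)\neq0$.
\item[(ii)] There is $\Phi_\infty$ with the following property. If $\Lambda$ is a tempered distribution which equals $I_\infty(p,s;\cdot\,,\Phi_\infty)$ on compactly supported functions, then $\Lambda(f)\neq0$ for some $f$ with $\widehat f\in C_c^\infty(\g^{\mathrm{rs}}(F_\infty))$.
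\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\varpi^{-d}\g(O)$ be the dual lattice of $\g(O)$. Choose $l$ with $X_p+\varpi^l\g(O)\subset\g^{\mathrm{rs}}$, and put
\[
f(X)=\mathbf 1_{X_p+\varpi^j\g(O)}(X)\,\psi\big(\varpi^{-j-d-l}\tr(X_p(X-X_p))\big).
\]
Then $\widehat f$ is supported on $\varpi^{-j-d-l}(X_p+\varpi^l\g(O))$. For large $j$, the phase is trivial where $c(X)=p$, by (\ref{phase}). So (I3) applies.

(ii) Take a nonzero $\Phi_\infty\geq0$ supported so near $e^*$ that $W_s(X_p)\neq0$. By (\ref{fiber}), near $X_p$ the distribution $\Lambda$ is a measure on the manifold $c^{-1}(p)$, with a continuous density which is nonzero at $X_p$. Let $m$ be the real dimension of this manifold.

Choose a Schwartz function $b\geq0$ with $b(0)>0$ and with $\widehat b$ compactly supported. Choose a real $A$ so large that $AX_p+\mathrm{supp}\,\widehat b\subset\g^{\mathrm{rs}}$. For real $T\geq1$ put
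\[
f_T(X)=b\big(T(X-X_p)\big)\,\psi\big(TA\tr(X_p(X-X_p))\big).
\]
Its Fourier transform is supported on $T(AX_p+\mathrm{supp}\,\widehat b)$. Outside a fixed neighborhood of $X_p$, every Schwartz seminorm of $f_T$ decays faster than any power of $T$. Near $X_p$, dilate local coordinates on $c^{-1}(p)$ by $T$. By (\ref{phase}), the phase then tends pointwise to one. By dominated convergence, $T^m\Lambda(f_T)$ tends to a nonzero multiple of the integral of $b$ over the tangent space, which is positive.
\end{proof}

\paragraph{Test functions at an inert place}
Let $v$ be good, let $p_1\in\cP(O)$ be irreducible modulo $\varpi$, and let $\Phi$ be standard. Put $X_1=X_{p_1}$. The vector $e^*$ is cyclic for $X_1$ over $O$, so the matrices which commute with $X_1$ modulo $\varpi^j$ are the polynomials in $X_1$. Hence the subgroup of $G(O)$ which centralizes $X_1$ modulo $\varpi^j$ has volume $\mu_j\asymp q^{-2\nu j}$. For $i\geq1$ put $t=q^{2i}$ and
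\[
\varphi_i(X)=\mu_{2i-1}^{-1}\,\mathbf 1_{X_1+\varpi^{2i-1}\g(O)}(X)\,\psi\big(\varpi^{-2i}\tr(X_1(X-X_1))\big).
\]

\begin{lemma}\label{inert}
Let $\sigma=\re(s)>0$.
\begin{itemize}
\item[(i)] One has $I_v(p,s;\varphi_i,\Phi)=a_i(p)\,I_v(p,s;\mathbf 1_{\g(O)},\Phi)$, where $a_i(p)$ is independent of $s$ and $|a_i(p)|\leq1$. Moreover $a_i(p_1)=1$, and $a_i(p)=0$ unless $p\equiv p_1$ modulo $\varpi^{2i-1}$.
\item[(ii)] The integral $I_v(p,s;\widehat\varphi_i,\Phi)$ vanishes unless the roots of $p$ become integral after multiplication by $\varpi^{2i}$ and $|\Delta(p)|=t^{2\nu}$. It is $\ll t^{-n-\nu(1-\sigma)}$, uniformly in $i$ and $p$.
\end{itemize}
\end{lemma}

\begin{proof}
If $p\equiv p_1$ modulo $\varpi$, then $O[x]/(p)$ is an unramified discrete valuation ring. So the only $X_p$-stable lattices are the multiples of $V(O)$. For any $f$ supported in $\g(O)$, it follows that
\begin{equation}\label{compact}
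I_v(p,s;f,\Phi)=\big(1-\omega_s(\varpi)^n\big)^{-1}\int_{G(O)}f(g^{-1}X_pg)\,dg.
\end{equation}

(i) Take $a_i(p)=\int_{G(O)}\varphi_i(g^{-1}X_pg)\,dg$. The support of the integrand is either empty or a coset of volume $\mu_{2i-1}$. It is empty unless $p\equiv p_1$ modulo $\varpi^{2i-1}$. For $p=p_1$ the phase is trivial by (\ref{phase}), since $4i-2\geq2i$ and $q$ is odd.

(ii) A direct computation gives
\[
\widehat\varphi_i(\varpi^{-2i}Y)=\mu_{2i-1}^{-1}\,q^{-(2i-1)n^2}\,\mathbf 1_{X_1+\varpi\g(O)}(Y)\,\psi\big(-\varpi^{-2i}\tr X_1Y\big),
\]
and the constant in front is $\asymp t^{2\nu-n^2}=t^{-n}$. Put $p'=c(\varpi^{2i}X_p)$. The integral vanishes unless $p'\equiv p_1$ modulo $\varpi$, which gives the assertions about the support.

By (\ref{chart}), $(\varpi^{2i}X_p,e^*)=(X_{p'},e^*)g_0$ with $\det g_0=\varpi^{2i\nu}$. Substituting $g\mapsto g_0^{-1}g$ and using (\ref{compact}) gives
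\[
I_v(p,s;\widehat\varphi_i,\Phi)\ll t^{\nu\sigma-n}\,\Big|\int_{G(O)}\mathbf 1_{X_1+\varpi\g(O)}(Y_g)\,\psi\big(-\varpi^{-2i}\tr X_1Y_g\big)\,dg\Big|,
\]
where $Y_g=g^{-1}X_{p'}g$. Replacing $g$ by $g(1+\varpi^iC)$, with $C\in\g(O)$, multiplies the integrand by $\psi(-\varpi^{-i}\tr([X_1,Y_g]C))$. After averaging over $C$, only those $g$ remain for which $Y_g$ commutes with $X_1$ modulo $\varpi^i$.

Modulo $\varpi^i$, such a $Y_g$ is a root of $p'$ in $O[X_1]$ which is congruent to $X_1$ modulo $\varpi$. By Hensel's lemma, this root is unique. The remaining $g$ therefore lie in one coset of the centralizer of $X_{p'}$ modulo $\varpi^i$. This coset has volume $\ll q^{-2\nu i}=t^{-\nu}$, which gives the bound.
\end{proof}

\end{document}
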